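\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\Dq}{D_{\mathrm{qc}}}
\newcommand{\Dg}{D_{\mathrm{gr}}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmpl}[defn]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{prps}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}

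\title{Spherical objects of codimension one and ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an orthogonally spherical object of codimension one, whose
normal bundle is ample and whose base is not uniruled, is the inclusion of
a divisor. The ambient variety is constructed from the spherical twist,
and the target category agrees with its twisted derived category away from
finitely many points. The target need not be geometric to begin with. If
it is a Calabi--Yau variety, then so is the normalisation of the new
variety. We deduce that a canonically polarised surface whose derived
category embeds into that of a Fano fourfold satisfies $c_1^2\le c_2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ and $Z$ be smooth projective varieties, and write $D(X)$ and $D(Z)$
for their bounded derived categories. Seidel and Thomas \cite{ST} attached
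an autoequivalence of $D(X)$ to each spherical object, and Horja \cite{Hor}
attached one to suitable subvarieties of $X$ fibred over $Z$. Anno and
Logvinenko \cite{AL1} gave the two constructions a common setting. An object
$E\in D(Z\times X)$ is \emph{orthogonally spherical over $Z$} if its
Fourier--Mukai transform $\Phi_E\colon D(Z)\to D(X)$ is a spherical functor
and its fibres $E_z$ are pairwise orthogonal. They proved a cohomological
criterion for this, and they showed that the co-twist of a nonzero such
object is
\[
N\otimes(-)[-d-1],\qquad d=\dim X-\dim Z,
\]
for a line bundle $N$ on $Z$. We call $d$ the \emph{codimension} of $E$.

The criterion decides whether a given $E$ is spherical. It does not tell us
where spherical objects come from: the fibres $E_z$ may be arbitrary
complexes, each supported on all of $X$. The problem posed in \cite{AL1},
that of describing the objects which have invertible twists, thus has a
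geometric half.

\smallskip
\emph{Problem: Does an orthogonally spherical object come from an actual
subvariety, once we are allowed to change the variety which realises the
category?}
\smallskip

We treat codimension one. The model is the pushforward from a smooth
divisor $Z$ in a variety $Y$. There $N$ is the normal bundle and the twist
is the tensor product with $\cO_Y(Z)$. Our main result says that, under a
positivity assumption, this model is forced. In the statement $\cC$ may be
the quasi-coherent derived category $\Dq(X)$ of any projective variety, or
the derived category of any connected smooth and proper DG algebra.

\begin{theorem*}[Theorem \ref{thm-main}]
Let $Z$ be a smooth projective variety of positive dimension which is not
uniruled. Let $F\colon\Dq(Z)\to\cC$ be a spherical functor with twist $T$
and co-twist $N[-2]$, where $N$ is an ample line bundle. Then
\[
Y=\Proj\bigoplus_{m\ge0}\Hom(\id,T^m)
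\]
is a projective variety whose smooth locus contains $Z$ as an ample divisor
with normal bundle $N$. The category $\cC$ is linear over $Y$, and
$T\simeq\cO_Y(Z)\otimes(-)$. Over an open set $U\supset Z$ with finite
complement, $\cC$ is the derived category of $U$ twisted by a Brauer class,
and $F$ is the pushforward along $Z\hookrightarrow U$.
\end{theorem*}

In the language of mirror symmetry, every such twist is a large radius
monodromy. The theorem is also a criterion for commutativity: one ample
divisor makes a category geometric away from finitely many points.

If $X$ is smooth and $\omega_X$ is trivial, then $N\simeq\omega_Z$, and the
assumptions on $Z$ and $N$ say just that $K_Z$ is ample. In this case $Y$
inherits the geometry of $X$.

\begin{theorem*}[Theorem \ref{thm-CY}]
Suppose moreover that $\cC=\Dq(X)$, where $X$ is a projective $n$-fold with
canonical singularities and $\omega_X\simeq\cO_X$. Then the normalisation of
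$Y$ is an $n$-fold with isolated canonical singularities and trivial
canonical bundle. If $n\ge3$, then
$\bigl(c_2(Z)-c_1(Z)^2\bigr)\cdot K_Z^{\,n-3}\ge0$.
\end{theorem*}

Spherical functors of codimension one arise in situations where no divisor
is in sight. If $D(Z)$ is a semiorthogonal component of a Fano variety of
dimension $\dim Z+2$, then restriction to an anticanonical divisor is such
a functor. So if $K_Z$ is ample and that divisor has canonical
singularities, $Z$ is an ample divisor in a Calabi--Yau variety (Theorem
\ref{thm-Fano}). For fourfolds this gives:

\begin{cor*}[Corollary \ref{cor-fourfolds}]
Let $S$ be a smooth projective surface with ample canonical bundle. If
$D(S)$ embeds fully faithfully into the derived category of a Fano manifold
of dimension at most four, then $K_S^2\le6\chi(\cO_S)$.
\end{cor*}

This excludes all ball quotients, all products of two curves of genus at
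least two, and all canonically polarised surfaces with $p_g=0$ and
$K^2\ge7$. The lower bounds for the dimension of a Fano host in \cite{KKLL}
come from Hodge numbers, which cannot tell a fake projective plane from
$\mathbb{P}^2$.

Several ingredients of the proof are old. Graded rings of natural
transformations into powers of the Serre functor were used by Bondal and
Orlov \cite{BO,Orl}, Toda \cite{Tod}, and Lieblich and Olsson \cite{LO}.
Those papers, like the birationality criterion of \cite{LLZ}, compare
varieties which are given in advance. Studying a graded algebra through its
quotient by a central element is the method of \cite{ATV}. The passage from
a semiorthogonal component to a spherical functor is due to Addington
\cite{Add}, and Calabrese and Thomas \cite{CT} found Calabi--Yau partners in
related examples coming from cubic fourfolds. The construction of forms
from Atiyah classes is taken from \cite{KM}. The new point is the existence
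of $Y$, which rests on lifting sections of $N^m$ to natural transformations
$\id\to T^m$. We show that the successive obstructions are derivations of
negative degree of the section ring of $Z$, and that these vanish.

We do not solve the problem above in higher codimension or for non-ample
$N$, and we do not describe $\cC$ over the finite set $Y\setminus U$.

Section \ref{sec-prelim} collects the preliminaries. Section
\ref{sec-divisorial} proves the main theorem, and Section \ref{sec-CY}
treats Calabi--Yau and Fano varieties. The Appendix shows that the finite
set, the Brauer class and some assumption on $Z$ are all needed.

\section{Preliminaries}\label{sec-prelim}

\emph{Notation:} We work over an algebraically closed field $k$ of
characteristic $0$. Varieties are integral, and $\cT_Z$ is the tangent
bundle of $Z$. Categories are $k$-linear presentable stable
$\infty$-categories. Functors are derived, $k$-linear and preserve colimits.
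Thus functors are given by kernels or bimodules, and $\Hom^j(\Psi,\Psi')$
means morphisms of degree $j$ between kernels. We sometimes evaluate a
natural transformation on an object to make a formula readable, but all
identities are meant on the level of kernels. A line bundle also denotes
the functor of tensoring with it, and
$\HH^j(Z,\cM)=\Hom^j(\id,\cM)$.

\begin{defn}
A category $\cC$ is \emph{of projective type} if:
\begin{enumerate}
\item it has a compact generator $G$ with
$\dim\bigoplus_j\Hom^j(G,G)<\infty$;
\item $\HH^{<0}(\cC)=0$, $\HH^0(\cC)=k$ and $\dim\HH^1(\cC)<\infty$.
\end{enumerate}
\end{defn}

This holds for $\Dq(X)$ with $X$ a projective variety. It also holds for
the derived category of a smooth and proper DG algebra which is
\emph{connected}, meaning that $\HH^{<0}=0$ and $\HH^0=k$.

\subsection{Spherical functors}

Let $F$ be a functor with left and right adjoints $L$ and $R$. Its twist $T$
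and co-twist $C$ are defined by the triangles $FR\to\id\to T$ and
$C\to\id\to RF$. The functor is \emph{spherical} if $T$ and $C$ are
equivalences. In that case \cite{AL2} we have $TF\simeq FC[2]$, and there
are triangles
\begin{equation}\label{eq-triangles}
T^{-1}\xrightarrow{t_0}\id\xrightarrow{\eta}FL,
\qquad
C^{-1}[-1]\to LF\xrightarrow{\varepsilon}\id,
\end{equation}
where $\eta$ and $\varepsilon$ are the adjunction unit and co-unit. If $C$
is an equivalence and there is some isomorphism $R\simeq CL[1]$, then $F$ is
spherical \cite{Add,Mea}.

\subsection{Linear categories}\label{sec-linear}

For a commutative graded $k$-algebra $A$ let $\Dg(A)$ be the derived
category of graded $A$-modules. A category is \emph{linear} over $A$, or
over a variety $Y$, if it is a module over $\Dg(A)$, or over $\Dq(Y)$. We
use three standard facts.

(a) Let $\mathcal{P}$ be the ordinary category of finite direct sums of the
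modules $A(m)$. Then $\Dg(A)$ is the stable presentable envelope of the
additive category $\mathcal{P}$. Hence a $k$-linear additive monoidal functor
from $\mathcal{P}$ to a monoidal category, whose product preserves colimits,
extends uniquely to a monoidal functor on $\Dg(A)$
\cite[\S1.3.3, \S4.8.1]{Lur}. A full subcategory with no morphisms of
negative degree has discrete mapping spaces, so it is an ordinary category.
No higher coherence is needed to define a functor from $\mathcal{P}$ into it.

(b) Adjoints of linear functors are linear. A compact object $G$ of a
$Y$-linear category $\cC$ has an algebra of inner endomorphisms $\sEnd_Y(G)$
in $\Dq(Y)$. Its formation commutes with the base change
$\cC_{Y'}=\cC\otimes_{\Dq(Y)}\Dq(Y')$. If $G$ is a generator, then $\cC$ is
the category of modules over $\sEnd_Y(G)$. See \cite{BFN,Per}.

(c) Let $\cA$ be an algebra in $\Dq(U)$, where $U$ is a smooth variety.
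Suppose that $\cA$ is a perfect complex with support $U$, and that
$\cA\otimes\cA^{\mathrm{op}}\to\sEnd_{\cO_U}(\cA)$ is an isomorphism. By
To\"en \cite{Toe} its category of modules is \'etale locally trivial, and is
classified by an element of
$H^1_{\text{\'et}}(U,\mathbb{Z})\times H^2_{\text{\'et}}(U,\mathbb{G}_m)$.
The first group vanishes since $U$ is normal. So this category is
$U$-linearly equivalent to $\Dq(U,\alpha)$ for a Brauer class $\alpha$.

\subsection{Miscellaneous}

Let $Z$ be a smooth projective variety of positive dimension, let $N$ be an
ample line bundle on it, and put $B=\bigoplus_m H^0(Z,N^m)$. The only
property of $(Z,N)$ that we need is
\begin{equation}\label{eq-star}
H^0(Z,\cT_Z\otimes N^{-r})=H^0(Z,\cT_Z^{\otimes2}\otimes N^{-r})=0
\qquad\text{for all } r\ge1.
\end{equation}

\begin{lemma}\label{lem-uniruled}
If $Z$ is not uniruled, then \eqref{eq-star} holds.
\end{lemma}

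\begin{proof}
By Miyaoka's theorem \cite{Miy1}, $\Omega_Z$ is nef on a general complete
intersection curve of high degree. Hence $\Omega_Z^{\otimes j}\otimes N^r$
is ample on such a curve, and its dual has no sections there. These curves
sweep out a dense subset of $Z$.
\end{proof}

\begin{lemma}\label{lem-derivation}
Let $\cV$ be a vector bundle with $H^0(\cV)=H^0(\cT_Z\otimes\cV)=0$, and let
$c\ge1$. Let $\partial\colon B_m\to H^0(\cV\otimes N^m)$, for $m\ge c$, be
linear maps with $\partial(fg)=f\partial g+g\partial f$. Then $\partial=0$.
\end{lemma}

\begin{proof}
For homogeneous $f$ of degree at least $c$ we have
$(k\oplus B_{\ge c})_f=B_f$. So $\partial$ extends by the quotient rule to a
derivation of sheaves
$\bigoplus_{m\in\mathbb{Z}}N^m\to\bigoplus_{m\in\mathbb{Z}}\cV\otimes N^m$.
Its part of degree $0$ is a section of $\cT_Z\otimes\cV$, hence zero. So
$\partial$ is $\cO_Z$-linear. Its part of degree $1$ is then a section of
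$\cV$, hence zero as well. The Leibniz rule gives the claim.
\end{proof}

\section{Divisorial spherical functors}\label{sec-divisorial}

\begin{defn}
A spherical functor $F\colon\Dq(Z)\to\cC$ is \emph{divisorial with normal
bundle $N$} if its co-twist is isomorphic to $N[-2]$.
\end{defn}

By \cite[\S3]{AL1} this includes $\Phi_E$ for every nonzero orthogonally
spherical object $E$ of codimension one. Throughout this section $\cC$ is of
projective type, $Z$ is smooth and projective of positive dimension, and $F$
is divisorial with ample normal bundle $N$. We fix an isomorphism
$TF\simeq FN$.

\subsection{The ring of the twist}

\begin{lemma}\label{lem-ext}
The functor $F$ is conservative. For a line bundle $\cM$ on $Z$ we have
$\Hom^{<0}(F,F\cM)=0$ and $\Hom^0(F,F\cM)=H^0(\cM)$. There are exact
sequences, natural in $\cM$,
\begin{gather}
0\to\HH^1(Z,\cM)\xrightarrow{F}\Hom^1(F,F\cM)
\xrightarrow{\nu}H^0(N\otimes\cM),\label{eq-normal}\\
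0\to H^1(\cM)\to\HH^1(Z,\cM)\to H^0(\cT_Z\otimes\cM).\label{eq-tangent}
\end{gather}
\end{lemma}

\begin{proof}
We have $\Hom^j(F,F\cM)=\Hom^j(\id,RF\cM)$. The triangle
$\id\to RF\to N[-1]$ gives the claims for $j\le0$ and the sequence
\eqref{eq-normal}. The sequence \eqref{eq-tangent} comes from the
local-to-global spectral sequence on $Z\times Z$.

If $FV=0$, then the transformation $N[-2]\to\id$ is invertible on $V$. A
high power of it is zero, because $\HH^j(Z,\cM)=0$ for $j>2\dim Z$. Hence
$V=0$.
\end{proof}

In particular $F\simeq F\cM$ only if $\cM$ is trivial. Suppose that
$F=\Phi_E$ with $X$ smooth and $\omega_X$ trivial. The criterion of
\cite{AL1} then gives $FN\simeq F\omega_Z$, so $N\simeq\omega_Z$, as stated
in the Introduction.

Put
\[
A_m=\Hom^0(\id,T^m),\qquad H_m=\Hom^1(\id,T^m),\qquad
W_m=\Hom^1(F,FN^m),
\]
and let $t=Tt_0\in A_1$. Horizontal composition makes $A=\bigoplus A_m$ a
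graded ring. The cone of $T^mt_0$ is $T^mFL$, and adjunction gives a
bijection
\begin{equation}\label{eq-hat}
\Hom^j(\id,T^mFL)\xrightarrow{\sim}\Hom^j(F,FN^m),\qquad
x\mapsto\hat x=T^mF\varepsilon\circ xF.
\end{equation}
By Lemma \ref{lem-ext} these groups vanish for $j<0$. Since
$\HH^{<0}(\cC)=0$, it follows that $\Hom^{<0}(\id,T^m)=0$ for all
$m\in\mathbb{Z}$. We also get exact sequences
\begin{equation}\label{eq-les}
0\to A_{m-1}\xrightarrow{t}A_m\to B_m\xrightarrow{o}H_{m-1}
\xrightarrow{t}H_m\to W_m.
\end{equation}
The map $A\to B$ is $a\mapsto aF$, so it is a ring homomorphism. It is
bijective in degree $0$, whence $A_m=0$ for $m<0$. By induction from
$H_0=\HH^1(\cC)$, the space $H_m$ is finite-dimensional for $m\ge0$.

\begin{prps}\label{prp-action}
The ring $A$ is commutative. The category $\cC$ is linear over $A$, with
$A(1)$ acting by $T$. The functor $F$ is linear, where $\Dg(A)$ acts on
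$\Dq(Z)$ through the pullback defined by $A\to B$.
\end{prps}

\begin{proof}
Let $\mathcal{E}$ be the monoidal category of endomorphisms of the arrow
$F$. Its objects are triples consisting of endofunctors $\Psi'$ of $\Dq(Z)$
and $\Psi$ of $\cC$, and an isomorphism $\Psi F\simeq F\Psi'$. Both
categories are $\mathcal{E}$-modules, and $F$ is a morphism of modules. The
functors $N$ and $T$ define an invertible object $\tau$ of $\mathcal{E}$.

The complex $\mathbf{R}\!\Hom(1,\tau^m)$ is the homotopy fibre product of
$\mathbf{R}\!\Hom(\id,N^m)$ and $\mathbf{R}\!\Hom(\id,T^m)$ over
$\mathbf{R}\!\Hom(F,FN^m)$. So Lemma \ref{lem-ext} gives
\[
\Hom^{<0}(1,\tau^m)=0,\qquad\Hom^0(1,\tau^m)=A_m.
\]

Every morphism $\tau\to\tau^{m+1}$ is of the form $a\otimes\tau$, and
$(a\otimes\tau)\circ t=(\tau^m\otimes t)\circ a$. By \eqref{eq-les},
precomposition with $t$ is therefore injective on such morphisms. Since
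$(t\otimes\tau)\circ t=(\tau\otimes t)\circ t$, we get
$t\otimes\tau=\tau\otimes t$. Then for any $a\in A_m$ we have
\[
(\tau\otimes a)\circ t=(t\otimes\tau^m)\circ a
=(\tau^m\otimes t)\circ a=(a\otimes\tau)\circ t,
\]
so $\tau\otimes a=a\otimes\tau$. For $b\in A_l$ it follows that
$a\otimes b=(a\otimes\tau^l)\circ b=(\tau^l\otimes a)\circ b=b\otimes a$.

Thus $A$ is commutative, and the finite sums of powers of $\tau$ form an
ordinary monoidal category equivalent to $\mathcal{P}$. By
\S\ref{sec-linear}(a) we obtain a monoidal functor $\Dg(A)\to\mathcal{E}$.
The resulting action on $\Dq(Z)$ agrees on $\mathcal{P}$ with the action by
pullback. Again by (a), the two actions are the same.
\end{proof}

We write $(m)$ for the action of $A(m)$ on either category. Put
$Q_r=A/t^rA$ and $Q=Q_1$. The pullback of $Q$ to $Z$ is an algebra whose top
cohomology sheaf is $\cO_Z$, in degree $0$. The augmentation to $\cO_Z$ and
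the linearity of $F$ give an associative and unital action
$\rho\colon Q\otimes F\to F$. Define a linear transformation
\[
\mu=\rho L\circ(Q\otimes\eta)\colon\ Q\otimes(-)\longrightarrow FL.
\]

\begin{lemma}\label{lem-mu}
The morphism $\mu$ is an isomorphism. Under \eqref{eq-hat}, the product on
$\bigoplus_{j,m}\Hom^j(\id,Q(m))$ induced by the multiplication of $Q$ gives
the usual product on $B$. On either side it gives the usual action of $B$ on
$W=\bigoplus W_m$.
\end{lemma}

\begin{proof}
Both $Q\otimes(-)$ and $FL$ are cones of $t_0$, so some isomorphism between
them is compatible with the maps from $\id$. The morphism $\mu$ is also
compatible with these maps. The difference factors through $T^{-1}[1]$, and
$\Hom^{-1}(T^{-1},FL)=0$. This proves the first claim.

By naturality $F\varepsilon\circ\mu F=\rho$, so $\hat x=\rho\circ xF$. Let
$x\colon\id\to Q(a)[i]$ and $y\colon\id\to Q(b)[j]$, with $ij=0$. Naturality
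of $x$ with respect to $\rho$, and associativity of $\rho$, give
\[
\widehat{xy}_V=\hat x_{V(b)}\circ\hat y_V .
\]
If $\hat x$ is multiplication by a section, this is the usual action. If
$\hat y$ is multiplication by a section, it is the usual action by
naturality of $\hat x$.
\end{proof}

From now on we identify $Q\otimes(-)$ with $FL$.

\subsection{Lifting sections}

Put $B^{(r)}_m=\Hom^0(\id,Q_r(m))$. These spaces form a graded ring
$B^{(r)}$, with a homomorphism $\phi\mapsto\bar\phi$ to $B^{(1)}=B$. The
sequence $0\to Q(-r)\to Q_{r+1}\to Q_r\to0$ has a connecting morphism
$\beta_r\colon Q_r\to Q(-r)[1]$. Composition with it defines
\[
d_r\colon B^{(r)}_m\longrightarrow W_{m-r},
\]
and $\phi$ lifts to $B^{(r+1)}$ if and only if $d_r\phi=0$.

\begin{lemma}\label{lem-leibniz}
We have $d_r(\phi\psi)=\bar\phi\,d_r\psi+\bar\psi\,d_r\phi$.
\end{lemma}

\begin{proof}
Let $\pi\colon Q_r\to Q$ be the projection. By Lemma \ref{lem-mu} it is
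enough to prove that
\[
\beta_r\circ\mathrm{mult}
=\mathrm{mult}\circ(\beta_r\otimes\pi+\pi\otimes\beta_r)
\]
as morphisms $Q_r\otimes Q_r\to Q(-r)[1]$. All of these are obtained by base
change from $k[t]$, so we may take $A=k[t]$. Then $Q_r\otimes Q_r$ is the
Koszul complex $A(-2r)\to A(-r)^{\oplus2}\to A$. A morphism from it to
$k(-r)[1]$ is determined by its restrictions along the two maps
$Q_r\to Q_r\otimes Q_r$ given by the unit. Both sides restrict to $\beta_r$
along each of them.
\end{proof}

The component $\nu\circ d_1$ is a derivation of $B$ of degree zero, so
positivity says nothing about it. It vanishes for a formal reason.

\begin{lemma}\label{lem-first}
We have $\nu\circ d_1=0$.
\end{lemma}

\begin{proof}
Let $\delta\colon FL\to\id(-1)[1]$ be the action of the connecting morphism
$Q\to A(-1)[1]$. It is linear, and $\delta\circ\eta=0$. A section $f\in B_m$
gives maps $f_V\colon V\to V(m)$, and it corresponds under \eqref{eq-hat} to
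$FfL\circ\eta$. Therefore
\begin{equation}\label{eq-d1}
(d_1f)_V=\delta_{FV}(m)\circ F(f_{LFV})\circ\eta_{FV}.
\end{equation}

Let $\iota\colon J\to LF$ be the fibre of $\varepsilon$. The functor $J$ is
linear, and its underlying functor is $N^{-1}[1]$ by \eqref{eq-triangles}.
Since $F\varepsilon\circ\eta F$ is the identity, $\delta F\circ F\iota$ is a
linear isomorphism $FJ\to F(-1)[1]$. By Lemma \ref{lem-ext} it comes from a
unique isomorphism $J\simeq\id(-1)[1]$, which then commutes with the
functors $(m)$. We use it to identify the two, so that
$\delta F\circ F\iota$ is the identity.

Consider the transformation
\[
h\colon LF\to LF(m),\qquad h_V=f_{LFV}-LF(f_V).
\]
Naturality and linearity of $\varepsilon$ give $\varepsilon(m)\circ h=0$.
Those of $\iota$, together with $f_{V(-1)[1]}=f_V(-1)[1]$, give
$h\circ\iota=0$. So $h=h_1\circ\varepsilon$ for some $h_1$. Precomposition
with $\varepsilon$ is injective on $\Hom^0(\id,N^m)$, because
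$\HH^{-2}(Z,N^{m+1})=0$. Hence $\varepsilon(m)\circ h_1=0$, and
\[
h=\iota(m)\circ h'\circ\varepsilon
\qquad\text{for some } h'\in\HH^1(Z,N^{m-1}).
\]
Now substitute $f_{LFV}=LF(f_V)+h_V$ into \eqref{eq-d1}. The first summand
contributes $\delta\circ\eta\circ F(f_V)=0$. The second contributes
$F(h'_V)$. Thus $d_1f=Fh'$, and this lies in the kernel of $\nu$ by
\eqref{eq-normal}.
\end{proof}

\begin{prps}\label{prp-lift}
If \eqref{eq-star} holds, then $A_m\to B_m$ is surjective for $m\gg0$.
\end{prps}

\begin{proof}
Choose $m_0\ge1$ such that $H^1(N^j)=0$ for $j\ge m_0$. We prove by
induction on $r\ge1$ that
\begin{equation}\label{eq-claim}
d_r=0\ \text{ on } B^{(r)}_m\ \text{ for all } m\ge m_0+r.
\end{equation}

Let $m\ge m_0+r$. By the inductive hypothesis $B^{(r)}_m\to B_m$ is
surjective. For $r\ge2$ its kernel consists of the elements $t\phi$ with
$\phi\in B^{(r-1)}_{m-1}$, and $d_r(t\phi)=d_{r-1}\phi=0$. So $d_r$ descends
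to maps
\[
d\colon B_m\to W_{m-r},\qquad m\ge m_0+r.
\]
They satisfy the Leibniz rule by Lemma \ref{lem-leibniz}.

We claim that $\nu\circ d=0$. For $r=1$ this is Lemma \ref{lem-first}. For
$r\ge2$ it follows from \eqref{eq-star} and Lemma \ref{lem-derivation} with
$\cV=N^{1-r}$. So $d$ takes values in $\HH^1(Z,N^{m-r})$. By
\eqref{eq-tangent} and the choice of $m_0$, this space embeds into
$H^0(\cT_Z\otimes N^{m-r})$. Now \eqref{eq-star} and Lemma
\ref{lem-derivation} with $\cV=\cT_Z\otimes N^{-r}$ give $d=0$. This proves
\eqref{eq-claim}.

Let $f\in B_m$ with $m>m_0$, and put $r=m-m_0+1$. By \eqref{eq-claim} we can
lift $f$ to some $\phi\in B^{(r)}_m$. Composing $\phi$ with
$Q_r\to A(-r)[1]$ gives an element $x\in H_{m_0-1}$ such that
\[
o(f)=t^{r-1}x,\qquad t^rx=0.
\]
The space $H_{m_0-1}$ is finite-dimensional and does not depend on $m$, so
the kernels of the powers of $t$ on it stabilise. For $m\gg0$ the second
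equality therefore implies $o(f)=0$. By \eqref{eq-les}, $f$ lifts to $A_m$.
\end{proof}

\subsection{The ambient variety}

\begin{theorem}\label{thm-main}
Let $\cC$ be a category of projective type and let $Z$ be a smooth
projective variety of positive dimension. Let $F\colon\Dq(Z)\to\cC$ be a
divisorial spherical functor with ample normal bundle $N$. Assume that $Z$
is not uniruled or, more generally, that \eqref{eq-star} holds. Then:
\begin{enumerate}
\item The ring $A=\bigoplus_{m\ge0}\Hom(\id,T^m)$ is a finitely generated
commutative domain. The variety $Y=\Proj A$ contains $Z$ as an ample Cartier
divisor with normal bundle $N$.
\item The category $\cC$ is linear over $Y$, and
$T\simeq\cO_Y(Z)\otimes(-)$.
\item There is a $Z$-linear equivalence $\cC_Z\simeq\Dq(Z)$. Under it $L$ is
the restriction to $Z$ and $F$ is the pushforward from $Z$.
\item There are a smooth open set $U\subset Y$ which contains $Z$ and has
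finite complement, a Brauer class $\alpha$ on $U$, and a $U$-linear
equivalence $\cC_U\simeq\Dq(U,\alpha)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By \eqref{eq-les} and Proposition \ref{prp-lift}, $A/tA$ is a subring of
$B$ which contains $B_m$ for $m\gg0$. So it is a finitely generated domain,
and $B$ is finite over it. As $t$ is a non-zero-divisor of positive degree,
$A$ is a finitely generated domain too. The zero scheme of $t$ in $Y$ is
$\Proj B=Z$.

Every point of $Y$ has a neighbourhood on which $A$ acquires a unit of
degree one. Away from $Z$ we take $t$. At a point of $Z$ we take a ratio of
nonvanishing elements of two consecutive large degrees. Hence $\cO_Y(1)$ is
an ample line bundle, equal to $\cO_Y(Z)$ and restricting to $N$. For the
same reason $Y$ is the complement of the vertex in $[\Spec A/\mathbb{G}_m]$.

(2) Choose homogeneous $f_1,\dots,f_s\in A$ of positive degree with no
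common zero on $Z$, and let $K$ be their Koszul complex. The restriction
$\Dg(A)\to\Dq(Y)$ is a monoidal localisation, and its kernel is generated by
the twists of $K\otimes Q$. For $G\in\cC$ we have
\[
K\otimes Q\otimes G\simeq K\otimes FLG\simeq F(K\otimes LG)=0,
\]
because $K$ is acyclic on $Z$. So the action of Proposition
\ref{prp-action} factors through $\Dq(Y)$. The same holds for the action on
$\Dq(Z)$, and $F$ and $L$ are $Y$-linear.

(3) The functor $L$ induces a $Z$-linear functor
$\bar L\colon\cC_Z\to\Dq(Z)$. Let $G$ be a compact generator of $\cC$. Then
$G|_Z$ is a compact generator of $\cC_Z$. Its image $LG$ is a compact
generator of $\Dq(Z)$, because $F$ preserves colimits and is conservative.
On endomorphisms of $G|_Z$ the functor $\bar L$ is the map
\[
\Hom^*(G,Q\otimes G)\longrightarrow\Hom^*(G,FLG)=\Hom^*(LG,LG)
\]
induced by $\mu$. This is bijective by Lemma \ref{lem-mu}, so $\bar L$ is an
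equivalence. The claim about $F$ follows by taking right adjoints.

(4) Put $\cA=\sEnd_Y(G)$. Its total cohomology sheaf is associated to the
graded $A$-module
\[
\Gamma=\bigoplus_{m\ge0}\Hom^*(G,T^mG).
\]
The space $\Gamma_0$ is finite-dimensional. In positive degrees
$\Gamma/t\Gamma$ embeds into $\bigoplus_{m\ge0}\Hom^*(LG,N^m\otimes LG)$,
which is a finitely generated $B$-module. So $\Gamma/t\Gamma$ is finitely
generated over $A$, and by Nakayama's lemma so is $\Gamma$. Thus $\cA$ has
bounded coherent cohomology.

Since $Z$ is a smooth Cartier divisor, $Y$ is smooth along $Z$, and so $\cA$
is perfect near $Z$. By (3) we have $\cA|_Z\simeq\sEnd_{\cO_Z}(LG)$ as
algebras. The map
$\cA\otimes\cA^{\mathrm{op}}\to\sEnd_{\cO_Y}(\cA)$ is therefore an
isomorphism on $Z$, hence near $Z$. The generator $LG$ has full support, so
the unit $\cO_Y\to\cA$ is nonzero on the derived fibre at each point of $Z$.
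It is then locally split near $Z$, and the support of $\cA$ contains a
neighbourhood of $Z$.

So \S\ref{sec-linear}(c) applies on a smooth open set $U\supset Z$, and
gives $\cC_U\simeq\Dq(U,\alpha)$. The closed set $Y\setminus U$ misses an
ample divisor, so it is finite.
\end{proof}

\section{Calabi--Yau and Fano varieties}\label{sec-CY}

\subsection{Calabi--Yau targets}

Theorem \ref{thm-main} alone does not restrict $Z$, since every polarised
variety is an ample divisor in its own projective cone. When the target is a
Calabi--Yau variety, its volume form rules out cones.

\begin{theorem}\label{thm-CY}
In Theorem \ref{thm-main} let $\cC=\Dq(X)$, where $X$ is a projective
variety of dimension $n$ with canonical singularities and
$\omega_X\simeq\cO_X$. Then the normalisation $Y^\nu$ of $Y$ has dimension
$n$, trivial canonical bundle and isolated canonical singularities. If
$n\ge3$, then
\begin{equation}\label{eq-chern}
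\bigl(c_2(Z)-c_1(Z)^2\bigr)\cdot K_Z^{\,n-3}\ge0.
\end{equation}
\end{theorem}

\begin{proof}
The pushforward $\Dq(U,\alpha)\simeq\cC_U\to\cC$ is fully faithful. For a
closed point $u\in U$ let $P_u$ be the image of the twisted skyscraper sheaf
at $u$. Then $\Hom^*(P_u,P_u)=\bigwedge^*T_uU$.

These objects form perfect families. Let $U'\to U$ be an \'etale map from an
affine variety on which $\alpha$ is trivial, so that
$\cC_{U'}\simeq\Dq(U')$. The graph $\gamma\colon U'\to U'\times Y$ is a
regular closed immersion, so $\gamma_*\cO_{U'}$ is perfect. Hence
\[
\gamma_*\colon\cC_{U'}\longrightarrow\cC_{U'\times Y}=\Dq(U'\times X)
\]
preserves compact objects. Let $P$ be the image of $\cO_{U'}$. It is a
perfect complex, and $\Phi_P$ is the pushforward $\cC_{U'}\to\cC$. In
particular the fibres of $P$ are the objects $P_u$, so these are perfect.

The variety $X$ is Gorenstein, so Serre duality applies to $P_u$. It shows
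that the top degree of $\Hom^*(P_u,P_u)$ is $n$, whence $\dim Y=n$. It also
shows that the trace
\[
\theta_u\colon\ {\textstyle\bigwedge^n}T_uU=\Hom^n(P_u,P_u)
\xrightarrow{\Tr}H^n(X,\cO_X)\simeq k
\]
is dual to the unit $k\to\Hom(P_u,P_u)$. So $\theta_u$ is an isomorphism.

Let $\tilde X\to X$ and $\tilde Y\to Y$ be projective resolutions, the
second one an isomorphism over $U$. Choose a smooth projective
compactification $V$ of $U'$ which maps to $\tilde Y$. The pullback of $P$
to $U'\times\tilde X$ extends to an object $\bar P$ of $D(V\times\tilde X)$.
Let $\mathrm{at}$ be its Atiyah class, and consider the K\"unneth component
of $\Tr(\mathrm{at}^n)$ in
\[
H^0(V,\Omega^n_V)\otimes H^n(\tilde X,\cO_{\tilde X}).
\]
Canonical singularities are rational, so the second factor is
$H^n(X,\cO_X)\simeq k$. We thus obtain a regular $n$-form on $V$.

Contracting $\mathrm{at}$ with a tangent vector $\xi$ at $v\in V$ gives, up
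to sign, the Kodaira--Spencer class of the family, cf.\ \cite{KM}. This is
the image of $\xi\in\Hom^1(\cO_v,\cO_v)$ under $\Phi_{\bar P}$. Traces
commute with pullback. Therefore, at a point of $U'$ lying over $u$, our
form equals $\theta_u$ multiplied by the constant $\pm n!$.

The charts $U'$ cover $U$, so the $\theta_u$ define a regular and nowhere
vanishing $n$-form $\theta$ on $U$. Its pullback to $V$ is regular. Taking
the trace along the generically finite map $V\to\tilde Y$, we see that
$\theta$ is regular on $\tilde Y$. Since $Y^\nu\setminus U$ is finite,
$\theta$ trivialises the canonical sheaf of $Y^\nu$. Its regularity on
$\tilde Y$ says that $Y^\nu$ has canonical singularities, and also that
$Y^\nu$ is not uniruled. By adjunction $N\simeq\omega_Z$.

Let $n\ge3$. Miyaoka \cite{Miy2} proved that $c_2\cdot H^{n-2}\ge0$ for
every ample $H$ on a non-uniruled normal projective $n$-fold which is smooth
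in codimension two and has nef canonical divisor. We apply this to $Y^\nu$
with $H=Z$. From $c(\cT_U|_Z)=c(\cT_Z)(1+K_Z)$ we get
$c_2(\cT_U)|_Z=c_2(Z)-c_1(Z)^2$, and \eqref{eq-chern} follows.
\end{proof}

The inequality is sharp: equality holds for smooth ample divisors in abelian
varieties.

\subsection{Semiorthogonal components of codimension two}

\begin{theorem}\label{thm-Fano}
Let $M$ be a smooth projective variety of dimension $n+1\ge3$, and let
$X\in|-K_M|$ be a variety with canonical singularities. Let $Z$ be a smooth
projective variety of dimension $n-1$ with ample canonical bundle. Suppose
that there is a fully faithful exact functor $\Phi\colon D(Z)\to D(M)$.

Then $Z$ is an ample divisor in the smooth locus of a projective $n$-fold
with trivial canonical bundle and isolated canonical singularities. If
$n\ge3$, then $Z$ satisfies \eqref{eq-chern}.
\end{theorem}

\begin{proof}
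By Orlov's theorem \cite{Orl}, $\Phi$ is a Fourier--Mukai transform. We
extend it to the quasi-coherent derived categories, where it is still fully
faithful. The kernels of its adjoints $\Phi^L$ and $\Phi^R$ satisfy
\[
\Phi^R\circ\omega_M\simeq\omega_Z\circ\Phi^L[-2].
\]
Let $i\colon X\to M$ be the inclusion and put $F=i^*\Phi$. Its adjoints are
$R=\Phi^Ri_*$ and $L=\Phi^L\omega_M^{-1}i_*[-1]$. The triangle
$\omega_M\to\id\to i_*i^*$ shows that its co-twist is
\[
C\simeq\Phi^R\omega_M\Phi\simeq\omega_Z\Phi^L\Phi[-2]\simeq\omega_Z[-2].
\]
Moreover $R\simeq\omega_Z\Phi^L\omega_M^{-1}i_*[-2]\simeq CL[1]$. So
$F\colon\Dq(Z)\to\Dq(X)$ is spherical, as in \cite{Add}, and it is
divisorial with ample normal bundle $\omega_Z$. The variety $Z$ is not
uniruled, and $\omega_X$ is trivial by adjunction. Theorems \ref{thm-main}
and \ref{thm-CY} now apply.
\end{proof}

\begin{cor}\label{cor-fourfolds}
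Let $S$ be a smooth projective surface with ample canonical bundle. If
$D(S)$ embeds fully faithfully into $D(M)$ for a Fano manifold $M$ of
dimension at most four, then $c_1(S)^2\le c_2(S)$. Equivalently,
$K_S^2\le6\chi(\cO_S)$.
\end{cor}

\begin{proof}
Multiplying $M$ by a projective space, we may assume that $\dim M=4$.
Kawamata \cite[Theorem 5.2]{Kaw} proved that the anticanonical system of a
Fano fourfold is nonempty, and that its general member has canonical
singularities. This member is normal and connected, hence integral. Theorem
\ref{thm-Fano} gives the first inequality, and Noether's formula turns it
into the second.
\end{proof}

\appendix
\section{Examples}

\begin{exmpl}
The finite set in Theorem \ref{thm-main} can be nonempty. Let
$g\colon X\to Y$ be a birational morphism from a smooth projective variety
onto a normal projective one, whose exceptional locus is nonempty and maps
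to a finite set. Let $Z\subset Y$ be a smooth ample divisor which misses
that set and is not uniruled. The pushforward from $Z$ to $X$ is divisorial,
with twist $g^*\cO_Y(Z)$. Hence $A_m=H^0(Y,\cO_Y(mZ))$, and the theorem
recovers $Y$. Over the images of the exceptional locus, $\Dq(X)$ is not a
twisted derived category of $Y$.
\end{exmpl}

\begin{exmpl}
The Brauer class can be nonzero. Let $X$ be a K3 surface, and let $Y$ be a
K3 surface which is a non-fine moduli space of stable sheaves on $X$. Then
$D(Y,\alpha)\simeq D(X)$ for some $\alpha\ne0$ \cite{Cal}. The class
$\alpha$ vanishes on any smooth ample curve $Z\subset Y$. The universal
sheaf on $Z\times X$ is therefore an orthogonally spherical object of
codimension one. The theorem recovers $Y$, and $\alpha$ is nonzero on every
nonempty open subset of $Y$.
\end{exmpl}

\begin{exmpl}
Condition \eqref{eq-star} cannot be dropped. Consider the graded algebra
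generated by $x$, $y$ and a central element $t$, all of degree one, subject
to $xy-yx=t^2$. It defines a noncommutative projective plane, and we let
$\cC$ be its derived category. The quotient by $t$ is $k[x,y]$. The
pushforward from the line $t=0$ is a divisorial spherical functor
$\Dq(\mathbb{P}^1)\to\cC$ with normal bundle $\cO(1)$. Inverting $t$ gives
the derived category of the Weyl algebra. If the conclusion of Theorem
\ref{thm-main} held, a point of $U\setminus Z$ would give a nonzero
finite-dimensional module over the Weyl algebra. No such module exists.
\end{exmpl}

\end{document}
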